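\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,booktabs,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\bS}{\boldsymbol{S}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\conv}{conv}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\title{On the Power of Semidefinite Programs\\ with Many Small PSD Blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study what can be achieved by semidefinite programs with $N$ positive semidefinite (PSD) constraints of size $k\times k$ and any number of auxiliary variables.
First, we show that the power of such programs for Boolean constraint satisfaction in $n$ variables changes only when $k$ crosses an integer power of $n$. If $k\le n^{t+1-\alpha}$ with $\alpha>0$, then the program is simulated, on $n^{\Omega(1)}$ variables, by level $t$ of the Lasserre hierarchy conditioned on $O(1+\log N/\log n)$ variables. That relaxation has blocks of size only $O(n^t)$.
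It follows that beating the trivial factor $1/2$ for Max-Cut with blocks of size $n^{1-\alpha}$ requires $\exp(n^{\Omega(1)})$ blocks. So does approximating level $t$ of the Lasserre hierarchy within a constant factor with blocks of size $n^{t-\alpha}$. For a single block, we obtain the sharp exponent in the theorem of Lee, Raghavendra and Steurer.
Second, we show that if a set contains the unit-trace $n\times n$ PSD matrices and has at most $R$ times their Gaussian width, then $k\log(2k)+\log N=\Omega(n/R^2)$. For constant $R$ this raises the bound $\exp(\Omega(\min\{n^{1/3},\sqrt{n/k}\}))$ of Song and Parrilo to the optimal $\exp(\Omega(n))$, for all $k\le cn/\log n$.
\end{abstract}

\section{Introduction}
The cost of solving a semidefinite program (SDP) depends strongly on the size of its largest PSD constraint. Many schemes therefore trade one large constraint for many small ones; see, e.g., \cite{AM,GLV}. In general, such a scheme optimizes over a set
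\begin{equation}\label{eq:lift}
 S=\pi\big((\bS_+^k)^N\cap \mathcal A\big),
\end{equation}
where $\bS^k_+$ is the cone of $k\times k$ PSD matrices, $\mathcal A$ is an affine subspace and $\pi$ is an affine map. We say that $S$ has an \emph{$(\bS_+^k)^N$-lift}, and we call the $N$ factors \emph{blocks}. The case $k=1$ is linear programming (LP).

Song and Parrilo \cite{SP}, extending work of Fawzi \cite{Faw} on LPs, proved that polynomially many blocks of size $o(n/\log^2n)$ cannot approximate $\bS_+^n$, and they asked whether their bounds are tight. Their results also leave open whether small blocks can replace a large one for a given optimization problem, or in the higher levels of an SDP hierarchy. This leads to the following question:
\begin{quote}\emph{
``What can be achieved with $N$ blocks of size $k$, and at which values of $k$ does the answer change?''}
\end{quote}
As in \cite{SP}, the set $S$ is fixed in advance and only the objective depends on the instance.

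\paragraph{Contributions}
We answer this question for Boolean optimization at every polynomial scale of $k$. We then give a finer answer for the PSD cone itself.

\bigskip\noindent
\emph{Blocks of Polynomial Size. }
Let $H_n=\{-1,1\}^n$. The following cones interpolate between the Sherali--Adams hierarchy ($t=0$) and the Lasserre hierarchy ($d=0$).

\begin{definition}\label{def:cone}
The cone $\Sigma_{d,t}$ consists of the sums of functions on the hypercube of the form $\one_{\{z_J=a\}}\,p(z)^2$, where $|J|\le d$, $a\in\{-1,1\}^J$ and $\deg p\le t$.
\end{definition}

\noindent
In $n$ variables this cone is described by at most $(2n+1)^d$ blocks of size at most $(n+1)^t$. Theorem~\ref{thm:main} shows that no other use of the blocks is essentially better. Suppose that $N$ blocks of size $n^{t+1-\alpha}$ certify all copies of a bounded-degree inequality in $m\le n^{\beta}$ variables, where $\beta>0$ is a small constant. Then, up to a small error, the inequality lies in $\Sigma_{d,t}$ with $d=O(\log N/\log n)$. Thus the size of the blocks determines the degree of the squares, and their number determines the amount of conditioning.

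For constraint satisfaction problems (CSPs), polynomially many blocks of size $n^{t+0.99}$ therefore give the same approximation guarantees as polynomially many blocks of size $O(n^t)$. In particular, blocks of size $n^{0.99}$ are no better than linear inequalities. For Max-Cut they cannot beat a random cut, whereas one block of size $n$ gives the factor $0.878$ \cite{GW}. We also show that expressive power does increase at every integer exponent.

\bigskip\noindent
\emph{Approximations of $\bS_+^n$ in the Average Sense. }
Let $D_n$ be the set of unit-trace matrices in $\bS_+^n$. Following \cite{SP}, a set $S\supseteq D_n$ is an \emph{average $\epsilon$-approximation} of $D_n$ if its Gaussian width is at most $1+\epsilon$ times that of $D_n$. We prove that this requires
\[
 k\log(2k)+\log N\ \ge\ \frac{c\,n}{(1+\epsilon)^2}.
\]
The bound is optimal in $N$, and optimal in $k$ up to the factor $\log(2k)$. We do not know how to remove that factor. The bound follows from Theorem~\ref{thm:random}, which applies to all relaxations of the cut polytope and to all objectives with random signs.

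\bigskip\noindent
\emph{Summary of Results. }
Table~\ref{tab} compares the consequences of the two theorems with earlier bounds.

\begin{table}[ht]
\centering\small
\caption{Overview for fixed accuracy. Here $\alpha,\gamma,c>0$ are constants.}\label{tab}
\begin{tabular}{p{0.29\textwidth}p{0.28\textwidth}p{0.32\textwidth}}
\toprule
Task & Earlier work & This paper\\
\midrule
Max-Cut beyond $1/2$ & $\log N\ge n^\gamma$ for LPs \cite{KMR} & $\log N\ge(n/k)^\gamma$ if $k\le n/\log^Cn$\\
Level-$t$ Lasserre body, $t\ge2$ & exact lifts, over $\RR^n$ \cite{Ave} & $\log N\ge n^\gamma$ if $k\le n^{t-\alpha}$\\
Copies of an inequality of Lasserre level $s$, with $N=1$ & $k\ge n^{(s-1)/2-o(1)}$ \cite{LRS} & $k\ge n^{s-o(1)}$ (sharp)\\
Average approximation of $D_n$ & $\log N\gtrsim\min\{n^{1/3},\sqrt{n/k}\}$ \cite{SP} & $\log N\gtrsim n$ if $k\le cn/\log n$ (sharp)\\
\bottomrule
\end{tabular}
\end{table}

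\paragraph{Discussion and Related Work}
\begin{itemize}
\item
General LPs for CSPs were reduced to the Sherali--Adams hierarchy by Chan, Lee, Raghavendra and Steurer \cite{CLRS} and by Kothari, Meka and Raghavendra \cite{KMR}. General SDPs were reduced to the Lasserre hierarchy by Lee, Raghavendra and Steurer \cite{LRS}, and Kothari and Lin \cite{KL} recently obtained nearly exponential bounds. These SDP results measure total size, so they cannot separate many small blocks from one large block.

\item
Our proof of Theorem~\ref{thm:main} uses the random planting of \cite{CLRS,LRS}, and a factorization of smoothed PSD-valued functions due to \cite{KL} (Lemma~\ref{lem:KL}). The main new step builds a decision tree for each block and renormalizes the block at every node. The depth of the tree is bounded in the manner of a switching lemma \cite{Has}.

\item
Like the theorem of \cite{KMR}, Theorem~\ref{thm:main} passes from $n$ to $n^{\Omega(1)}$ variables, and so it gives bounds of the form $\exp(n^\gamma)$. For Max-Cut this form is unavoidable, since LPs of size $\exp(n^\gamma)$ beat $1/2$ for every $\gamma>0$ \cite{HST}.

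\item
Averkov \cite{Ave} determined the block size needed to represent cones of sums of squares on $\RR^n$ exactly. Corollary~\ref{cor:lasserre} is a counterpart for constant-factor approximations on the hypercube.

\item
Song and Parrilo discuss replacing each block by a polyhedral cone. A direct net argument needs accuracy about $1/N$ in each block, and costs $N^{O(k)}$ inequalities. The main step toward Theorem~\ref{thm:random} is to show that, after smoothing, the cost is only $k^{O(k)}N^{O(1)}$ (Proposition~\ref{prop:lin}). We combine this with a decomposition into nonnegative functions of few variables, in the spirit of \cite{GLMWZ,KMR}.
\end{itemize}

\paragraph{Organization}
Section~\ref{sec:back} collects background material. Section~\ref{sec:poly} treats blocks of polynomial size, and Section~\ref{sec:avg} treats random objectives and the PSD cone. These two sections are independent. The lemmas of Section~\ref{sec:back} that need proof are proved in the appendix.

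\paragraph{Notation}
We write $[n]=\{1,\dots,n\}$ and $[a]_+=\max\{a,0\}$. Logarithms are natural. The space $\bS^n$ of symmetric matrices carries the trace inner product, and $X_I$ is a principal submatrix. The support function of $S$ is $h_S$, and its Gaussian width is $w_G(S)=\E h_S(G)$ for a standard Gaussian $G\in\bS^n$. For $x,y\in H_n$, we write $xy$ for the entrywise product, $x_J$ for the restriction to $J$, and $x^U=\prod_{i\in U}x_i$. Expectations on $H_n$ are uniform.

\section{Background}\label{sec:back}

\subsection{Lifts and Factorizations}
A family of functions on $H_n$ has an \emph{$(N,k)$-factorization} if there are maps $f_1,\dots,f_N:H_n\to\bS_+^k$ such that every member $F$ can be written as
\[
 F(x)=\sum_{i=1}^N\ip{f_i(x)}{g_i},\qquad g_i=g_i(F)\in\bS_+^k .
\]
The next lemma is standard; see \cite{GPT} for (a) and \cite{BDP} for rescalings of type (b).

\begin{lemma}\label{lem:fact}
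(a) Let $S$ have an $(\bS_+^k)^N$-lift and contain points $v_x$, $x\in H_n$. Then the functions $x\mapsto\ell(v_x)$, with $\ell$ affine and nonnegative on $S$, have an $(N+1,k)$-factorization.

(b) If a family of $[0,1]$-valued functions has an $(N,k)$-factorization, then it has one with $\tr f_i(x)\le1$ and $\tr g_i(F)\le k$ for all $i,x,F$.
\end{lemma}

\subsection{Fourier Analysis on the Hypercube}
For a scalar- or matrix-valued function $f=\sum_U\hat f(U)x^U$, the noise operator is $T_\rho f=\sum_U\rho^{|U|}\hat f(U)x^U$. Equivalently, $T_\rho f(x)=\E f(x\omega)$, where the signs $\omega_i$ are independent with mean $\rho$. We put $\|f\|_2^2=\E\|f(x)\|_F^2$. For scalar functions we also use
\[
 \|f\|_A=\sum_U|\hat f(U)|\qquad\text{and}\qquad (f*g)(z)=\E_yf(zy)g(y).
\]
The norm $\|\cdot\|_A$ is submultiplicative, and $\|\one_{\{z_J=a\}}\|_A=1$. By Cauchy--Schwarz, $\|f*g\|_A\le\|f\|_2\|g\|_2$. The same holds for matrix-valued $f,g$, with the inner product in place of the product.

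We need one case of Borell's reverse hypercontractive inequality \cite{Bor,MORSS}. It states that $\|T_\rho f\|_q\ge\|f\|_p$ for $f\ge0$, $q<p<1$ and $0\le\rho\le\sqrt{(1-p)/(1-q)}$. The choice $p=\rho=1/2$, $q=-1$ gives the following.

\begin{lemma}\label{lem:rev}
If $B\subseteq H_n$ has measure $\beta>0$, then $\E[1/T_{1/2}\one_B]\le\beta^{-2}$.
\end{lemma}

The construction in the next lemma is from \cite[Section 1.2]{KL}. We bound the Fourier weights by the mean trace rather than by the largest operator norm.

\begin{lemma}\label{lem:KL}
Let $B:H_n\to\bS_+^k$ satisfy $\E B=I_k$ and $B\preceq\beta I_k$. Let $0<\delta<1$, and let $L$ be a positive integer. Then $T_{1-\delta}B=\Psi\Psi^T+E$ for matrix-valued functions $\Psi,E$ with $0\preceq E\preceq4^{-L}\beta I_k$ and
\[
 \sum_U\binom{|U|}{s}\|\hat\Psi(U)\|_F^2\le kL\,(L/\delta)^s\qquad\text{for all }s\ge0 .
\]
\end{lemma}

\subsection{The Cones $\Sigma_{d,t}$ and Relaxations of CSPs}
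Functions in $\Sigma_{d,t}$ have degree at most $d+2t$. We use two ways of absorbing errors into this cone.

\begin{lemma}\label{lem:absorb}
The following hold for functions on $H_m$.

(a) If $\deg\zeta\le d+2t$, then $\zeta+\|\zeta\|_A\in\Sigma_{d,t}$.

(b) If $q\in\Sigma_{0,t}$ and $0<\delta<1$, then $T_{1-\delta}\,q-\big(\frac{\delta}{4m}\big)^t\,\E q\in\Sigma_{0,t}$.
\end{lemma}

Fix a set of Boolean predicates of arity at most $r$. We identify an instance of the associated CSP with the function $\mathfrak I:H_n\to[0,1]$ that gives the fraction of satisfied constraints. As in \cite{CLRS}, a \emph{relaxation} consists of a convex set $S$, points $v_x\in S$, and affine functions $\ell_{\mathfrak I}$ with $\ell_{\mathfrak I}(v_x)=\mathfrak I(x)$. For $s\le c\le1$, it is a \emph{$(c,s)$-approximation} if $\max\mathfrak I\le s$ implies $\sup_S\ell_{\mathfrak I}\le c$.

For $d+2t\ge r$, the \emph{$(d,t)$-relaxation} maximizes $\pE\,\mathfrak I$ over the linear functionals $\pE$ on polynomials of degree at most $d+2t$ that satisfy $\pE1=1$ and are nonnegative on $\Sigma_{d,t}$. It has one block of size at most $(n+1)^t$ for each pair $(J,a)$ in Definition~\ref{def:cone}.

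\section{Blocks of Polynomial Size}\label{sec:poly}

\subsection{Theorem Statements}
The \emph{copies} in $H_n$ of a function $F$ on $H_m$ are the functions $x\mapsto F(x_{j_1},\dots,x_{j_m})$ with $j_1<\dots<j_m$.

\begin{theorem}\label{thm:main}
For every $r\ge1$ there is a constant $C_r$ with the following property. Let $F:H_m\to[0,1]$ have degree at most $r$. Let $n\ge3$ and $t\ge0$ be integers, let $0<\epsilon\le1/2$, and let $\Delta\ge(m\epsilon^{-1}\log n)^{C_r}$. Suppose that the copies of $F$ in $H_n$ have an $(N,k)$-factorization with
\[
 k\le(n/\Delta)^{t+1}.
\]
Put $d=\lfloor4\log N/\log\Delta\rfloor$. Then $\|F-P\|_A\le\epsilon$ for some $P\in\Sigma_{d,t}$. Consequently, $F+\epsilon\in\Sigma_{d',t}$ for $d'=\max\{d,r-2t\}$.
\end{theorem}

The first consequence describes the power of each block size for CSPs.

\begin{corollary}\label{cor:csp}
Fix a Boolean CSP, an integer $t\ge0$ and $\alpha>0$. There are $\beta,C>0$ such that the following holds for large $n$. Suppose that some $(c,s)$-approximation on $n$ variables has an $(\bS_+^k)^N$-lift with $k\le n^{t+1-\alpha}$. Then the $(d,t)$-relaxation with $d=\lceil C(1+\log N/\log n)\rceil$ is a $(c+1/m,s)$-approximation on $m$ variables, for all $2\le m\le n^\beta$.
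\end{corollary}

\begin{corollary}\label{cor:cut}
For $0<\epsilon<1/4$ there are $\gamma,C>0$ such that the following holds for large $n$ and $k\le n/\log^Cn$. If a $(1-\epsilon,\frac12+\epsilon)$-approximation for Max-Cut on $n$ vertices has an $(\bS_+^k)^N$-lift, then $N\ge\exp((n/k)^\gamma)$.
\end{corollary}

Next, let $\mathcal L_t$ be the level-$t$ Lasserre body, i.e., the set of moment vectors $(\pE x^U)_{1\le|U|\le2t}$ of the $(0,t)$-relaxation on $H_n$. It contains the origin and is described by one block of size $O(n^t)$.

\begin{corollary}\label{cor:lasserre}
Fix an integer $t\ge1$, $R\ge1$ and $\alpha>0$. There is $\gamma>0$ such that, for large $n$, if $\mathcal L_t\subseteq S\subseteq R\mathcal L_t$ and $S$ has an $(\bS_+^k)^N$-lift with $k\le n^{t-\alpha}$, then $N\ge\exp(n^\gamma)$.
\end{corollary}

Lastly, we determine the PSD rank of the pattern matrices of \cite{LRS} up to logarithmic factors.

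\begin{corollary}\label{cor:lrs}
Fix $F:H_m\to[0,1]$, and let $s$ be the least integer with $F\in\Sigma_{0,s}$. For large $n$, the least $k$ for which the copies of $F$ in $H_n$ have a $(1,k)$-factorization satisfies $(n/\log^Cn)^s\le k\le(n+1)^s$, where $C$ depends only on $F$.
\end{corollary}

\subsection{Proof of Theorem \ref{thm:main}}
We plant $F$ on random coordinates. After smoothing and normalization, a block has a square root whose squared derivatives of order $s$ have total weight about $k$. There are about $n^s$ such derivatives, so for $s>t$ a typical one is small. When a large one falls on the planted coordinates, we condition on these coordinates and normalize again. This happens so rarely that a single planting works for all $N$ blocks.

\paragraph{Step 1. Parameters}
If $d\ge m$ or $t\ge m$, then $\Sigma_{d,t}$ contains all nonnegative functions. So assume $d,t<m$. Since $k\ge1$, we have $\Delta\le n$. It follows that $m/\epsilon\le n$, and that $\log N$ and $\log k$ are at most $m\log n$. Put
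\[
 \delta=\frac{\epsilon}{8r(m+1)^r},\quad \rho=1-\delta,\quad
 \kappa=\frac{\epsilon}{4Nk},\quad
 \gamma=\Big(\frac{\delta}{4m}\Big)^{t+1},\quad
 \theta=\frac{\delta}{100m^3}.
\]
Let $L$ be the least positive integer with $4^{-L}\cdot2/\kappa\le3^{-m}\gamma/2$. Then $L=O_r(m\log n)$. For $C_r$ large enough, the number $p=2mL^2/(\delta\theta^2\Delta)$ therefore satisfies
\begin{equation}\label{eq:p}
 4mp\le\tfrac12\Delta^{-1/2}.
\end{equation}

Normalize the factorization as in Lemma~\ref{lem:fact}(b). Set $\phi_i=f_i+\kappa I_k$, so that $\kappa I_k\preceq\phi_i\preceq2I_k$. Take $m$ consecutive disjoint intervals in $[n]$, each of length $b=\lfloor n/m\rfloor\ge n/(2m)$. Choose $j=(j_1,\dots,j_m)$ by picking one element of each interval, uniformly and independently. For $I\subseteq[m]$, write $j_I=\{j_u:u\in I\}$.

\paragraph{Step 2. A Decision Tree for Each Block}
Fix $i\in[N]$. A \emph{state} is a pair $(J,a)$ with $J\subseteq[m]$ and $a\in\{-1,1\}^J$. Given a state, apply noise with parameter $\rho^2$ to the coordinates $j_J$ of $\phi_i$, and then set these coordinates to $a$. Call the resulting function of the other coordinates $B$. The restriction of $T_{\rho^2}\phi_i$ to $\{x_{j_J}=a\}$ is then $T_{\rho^2}B$.

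We still have $\kappa I_k\preceq B\preceq2I_k$. Put $W=(\E B)^{1/2}$ and apply Lemma~\ref{lem:KL} to $W^{-1}BW^{-1}$, with $\beta=2/\kappa$. This gives
\begin{equation}\label{eq:node}
 T_\rho B=W(\Psi\Psi^T+E)W,\qquad 0\preceq E\preceq\tfrac12 3^{-m}\gamma I_k,\qquad \E\Psi\Psi^T\preceq I_k .
\end{equation}
These objects depend on $j$ only through $j_J$. For $I\subseteq[m]\setminus J$ define
\[
 w(I)=\sum_{U\supseteq j_I}\|\hat\Psi(U)\|_F^2 ,
\]
and call $I$ \emph{bad} for the state if $|I|>t$ and $w(I)>\theta^{2|I|}$.

Let $s=|I|>t$. A fixed set $U$ contains $j_I$ with probability at most $\binom{|U|}sb^{-s}$. Also, $k\le(n/\Delta)^s$. Lemma~\ref{lem:KL} and Markov's inequality give
\begin{equation}\label{eq:bad}
 \Pr[\,I\text{ is bad}\mid j_J\,]\le kL\Big(\frac{L}{\delta\theta^2b}\Big)^s\le p^s .
\end{equation}

For each $j$ we build a decision tree on $z\in H_m$, starting from $J=\emptyset$. If no set is bad for the current state, then the state is a leaf. Otherwise we take the first bad set $I$ in a fixed order, query $z_I$, and pass to the state $(J\cup I,(a,z_I))$.

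A node with $|J|=u$ is described by a sequence of disjoint nonempty sets of total size $u$, together with $u$ signs. There are at most $(4m)^u$ such descriptions. For a description to occur in the tree, each of its sets must be bad for the state formed by the earlier ones. Expose the coordinates of $j$ one set at a time. By \eqref{eq:bad}, the description occurs with probability at most $p^u$. Let $D=\lfloor2\log N/\log\Delta\rfloor$. By \eqref{eq:p}, the tree has a node with $|J|>D$ with probability at most
\[
 \sum_{u>D}(4mp)^u\le\Delta^{-(D+1)/2}<1/N .
\]
We can therefore fix $j$ so that $|J|\le D\le d/2$ at every leaf of all $N$ trees. Let $g_1,\dots,g_N$ be the factors of the copy of $F$ on these coordinates.

\paragraph{Step 3. The Contribution of a Leaf}
Consider a leaf $(J,a)$ of the $i$-th tree. Put $h=Wg_iW$ and $\lambda=\tr h$. Denote the unqueried planted coordinates by $z=(x_{j_u})_{u\notin J}$, and the unplanted coordinates by $x'$. Expand $\Psi=\sum_{I\subseteq[m]\setminus J}z^I\Psi_I(x')$. Then $\E\Psi_I\Psi_I^T\preceq I_k$ and $\E\|\Psi_I\|_F^2\le w(I)$. Since no set is bad,
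\begin{equation}\label{eq:coef}
 \E\|h^{1/2}\Psi_I\|_F^2\le
 \begin{cases}\lambda&\text{if }|I|\le t,\\ \lambda\theta^{2|I|}&\text{if }|I|>t.\end{cases}
\end{equation}
Write
\[
 \E_{x'}\ip{T_\rho B}{g_i}=q(z)+\zeta(z),\qquad
 q(z)=\E_{x'}\Big\|h^{1/2}\sum_{|I|\le t}z^I\Psi_I(x')\Big\|_F^2\in\Sigma_{0,t}.
\]
By \eqref{eq:node}, $\zeta$ is the sum of $\E_{x'}\ip Eh$ and of the terms $z^Iz^{I'}\E\ip{h^{1/2}\Psi_I}{h^{1/2}\Psi_{I'}}$ with $\max\{|I|,|I'|\}>t$. Note that
\[
 X:=\sum_{|I|\le t}2^{|I|}\le(3m)^t,\qquad
 Y:=\sum_{|I|>t}(2\theta)^{|I|}\le2(2m\theta)^{t+1}\le1 .
\]
Hence $2XY+Y^2\le3XY\le2(6m^2\theta)^{t+1}\le\gamma/2$. Each Fourier coefficient of $\E_{x'}\ip Eh$ is at most $3^{-m}\gamma\lambda/2$ in absolute value. With \eqref{eq:coef} and Cauchy--Schwarz, we obtain
\begin{equation}\label{eq:zeta}
 \sum_U2^{|U|}|\hat\zeta(U)|\le(2XY+Y^2)\lambda+\gamma\lambda/2\le\gamma\lambda .
\end{equation}
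Since $\E(q+\zeta)=\ip{W^2}{g_i}=\lambda$, it follows that $\E q\ge\lambda/2$. Lemma~\ref{lem:absorb}(b) now gives $T_\rho q-\gamma\lambda\in\Sigma_{0,t}$.

Split $T_\rho\zeta=\zeta'+\zeta''$, where $\zeta'$ collects the monomials of degree at most $|J|$. By \eqref{eq:zeta} and Lemma~\ref{lem:absorb}(a), $\gamma\lambda+\zeta'\in\Sigma_{|J|,0}$. Since $2|J|\le d$, we conclude that
\begin{equation}\label{eq:leaf}
 \one_{\{z_J=a\}}(T_\rho q+\zeta')\in\Sigma_{d,t}
 \qquad\text{and}\qquad
 \|\one_{\{z_J=a\}}\zeta''\|_A\le2^{-|J|}\gamma\lambda .
\end{equation}

\paragraph{Step 4. Concluding the Proof}
We have $F(x_{j_1},\dots,x_{j_m})+\kappa'=\sum_i\ip{\phi_i(x)}{g_i}$, where $\kappa'=\kappa\sum_i\tr g_i\le\epsilon/4$. Apply $T_{\rho^2}$ and average over $x'$. The leaves of each tree partition $H_m$, so
\[
 T_{\rho^2}F+\kappa'=\sum_i\sum_{\text{leaves}}\one_{\{z_J=a\}}\,T_\rho(q+\zeta).
\]
Taking expectations gives $\sum_i\sum_{\text{leaves}}2^{-|J|}\lambda=\E F+\kappa'\le2$. Let $P\in\Sigma_{d,t}$ be the sum of the functions on the left of \eqref{eq:leaf}. Then
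\[
 \|F-P\|_A\le\|F-T_{\rho^2}F\|_A+\kappa'+2\gamma\le2r\delta(m+1)^r+\frac\epsilon4+\frac\epsilon4\le\epsilon .
\]
Finally, $F-P$ has degree at most $d'+2t$. Lemma~\ref{lem:absorb}(a) gives $F+\epsilon\in\Sigma_{d',t}$. \qed

\subsection{Proofs of the Corollaries}

\begin{proof}[Proof of Corollary \ref{cor:csp}]
Let $\mathfrak I$ be an instance on $m$ variables with $\max\mathfrak I\le s$. Its copies are instances on $n$ variables with the same maximum. By Lemma~\ref{lem:fact}(a), the copies of $F=c-\mathfrak I$ have an $(N+1,k)$-factorization. Apply Theorem~\ref{thm:main} with $\Delta=n^{\alpha/(t+1)}$ and $\epsilon=1/m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cut}]
Charikar, Makarychev and Makarychev \cite{CMM} proved that there is $\gamma'=\gamma'(\epsilon)>0$ with the following property. For all large $m$, some Max-Cut instance $\mathfrak I$ on $m$ vertices has $\max\mathfrak I\le\frac12+\epsilon$, while its $(\lfloor m^{\gamma'}\rfloor,0)$-relaxation has value at least $1-\epsilon/2$. Thus $F=1-\epsilon-\mathfrak I$ satisfies $F+\epsilon/4\notin\Sigma_{\lfloor m^{\gamma'}\rfloor,0}$.

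Take $\Delta=n/k$, $m=\lfloor\Delta^{1/(2C_2)}\rfloor$ and $C=3C_2$. Theorem~\ref{thm:main} applies with $t=0$ and accuracy $\epsilon/4$. It gives $4\log(N+1)/\log\Delta>\lfloor m^{\gamma'}\rfloor$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lasserre}]
Split $m=\ell t$ variables into $\ell$ groups of size $t$, and let $w_i$ be the product of the variables in group $i$. For large $\ell$, set
\[
 F=\frac{(\sum_iw_i)^2+(R-1)\ell}{2\ell^2}\in[0,1],\qquad
 \mu=1-\tau\sum_{i<i'}w_iw_{i'},\qquad\tau=\ell^{-1/2}.
\]
If $\deg p\le t$, then the linearization of $p^2+(R-1)\E p^2$ is nonnegative on $R\mathcal L_t$, and hence on $S$. So the copies of $F$ have an $(N+1,k)$-factorization. Also, $\E\mu=1$ and $\E[\mu F]=(R-\tau(\ell-1))/(2\ell)<-1/\ell$.

We claim that $\E[\mu P]\ge0$ for all $P\in\Sigma_{d,t-1}$, where $d=\lfloor\ell^{1/4}/2\rfloor$. After splitting subcubes, it suffices to treat $p^2$ with $\deg p<t$ on a subcube that fixes at most $d$ whole groups. On this subcube,
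\[
 \mu=\mu_0+\mu_1\sum_{i\text{ free}}w_i+(\text{monomials of degree }2t),\qquad
 \mu_0\ge1-\tau d^2\ge\tau d\ge|\mu_1|.
\]
Thus $\mu$ differs from the nonnegative function $\mu_0\prod_{i\text{ free}}(1+w_i\mu_1/\mu_0)$ only by monomials of degree at least $2t$. These are orthogonal to $p^2$, which proves the claim.

Hence $F+1/\ell\notin\Sigma_{d,t-1}$. Apply Theorem~\ref{thm:main} with $t-1$ in place of $t$, with $\Delta=n^{\alpha/t}$, and with $\ell=\lfloor n^\beta\rfloor$ for a small $\beta>0$. It gives $4\log(N+1)/\log\Delta>d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lrs}]
For the upper bound, take $f_1(x)=(x^Ux^{U'})_{|U|,|U'|\le s}$. For the lower bound, assume $s\ge1$. The cone $\Sigma_{0,s-1}$ is closed, so $F$ has positive distance from it. Apply Theorem~\ref{thm:main} with $\epsilon$ below this distance, $t=s-1$ and $N=1$, so that $d=0$.
\end{proof}

\section{Approximations of $\bS_+^n$ in the Average Sense}\label{sec:avg}
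Theorem~\ref{thm:main} loses a power of $n$ in the number of variables. For random quadratic objectives, a different argument avoids this loss.

\subsection{Theorem Statements}

\begin{theorem}\label{thm:random}
There is an absolute constant $c>0$ with the following property. Let $S\subseteq\bS^n$ contain $xx^T$ for all $x\in H_n$ and have an $(\bS_+^k)^N$-lift. Let $G\in\bS^n$ have zero diagonal and independent, symmetrically distributed entries above the diagonal. Then for every $L\ge k\log(2k)+\log N$,
\[
 \Pr\Big[\,h_S(G)\ge\frac{c}{\sqrt L}\sum_{i,j}|G_{ij}|\,\Big]\ge1-e^{-L}.
\]
\end{theorem}

For Gaussian $G$, one block of size $n$ certifies $\max_{x\in H_n}x^TGx=O(n^{3/2})$. The theorem shows that $N$ blocks of size $k$ lose a factor $\Omega(\sqrt{n/L})$ against this bound.

\begin{corollary}\label{cor:avg}
If $n\ge2$ and an average $\epsilon$-approximation of $D_n$ has an $(\bS_+^k)^N$-lift, then $k\log(2k)+\log N\ge c'n/(1+\epsilon)^2$, where $c'>0$ is an absolute constant.
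\end{corollary}

\begin{proof}
Let $S$ be the approximation, and put $L=k\log(2k)+\log N\ge\log2$. Let $G_0$ be the off-diagonal part of a standard Gaussian matrix. Then $h_S(G_0)\ge0$, because $I_n/n\in S$. Apply Theorem~\ref{thm:random} to $nS$, conditionally on the absolute values of the entries of $G_0$. With Jensen's inequality, this gives
\[
 w_G(S)\ge\E h_S(G_0)\ge\frac{c\,(n-1)}{2\sqrt{\pi L}} .
\]
It remains to recall that $w_G(D_n)=\E\lambda_{\max}(G)=\Theta(\sqrt n)$.
\end{proof}

An elementary construction shows how sharp this is.

\begin{proposition}\label{prop:upper}
Let $n\ge2$, and let $r$ be an integer with $\log n\le r\le n$. There are sets $S_2\supseteq S_1\supseteq D_n$ of Gaussian width $O(\sqrt{n/r})\,w_G(D_n)$ such that $S_1$ has a lift with $n^2$ blocks of size $2r$, and $S_2$ has a lift with $e^{O(r)}$ blocks of size $1$.
\end{proposition}

\begin{proof}
Partition $[n]$ into $q\le2n/r$ parts of size at most $r$. Let $S_1$ consist of the unit-trace matrices that are PSD on the union of any two parts. For $X\in S_1$, the submatrix $X_{ab}$ between parts $a$ and $b$ has nuclear norm at most $(\tr X_{aa}+\tr X_{bb})/2$. These bounds sum to $q$.

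Let $\mathcal N$ be a union of symmetric $\frac14$-nets of the unit spheres supported on the parts, with $|\mathcal N|\le2q\,9^r$. For every $G\in\bS^n$,
\[
 h_{S_1}(G)\le q\max_{a,b}\|G_{ab}\|_{op}\le2q\max_{u,v\in\mathcal N}u^TGv .
\]
So $S_1$ lies in the unit-trace section $S_2$ of $q\conv\{uv^T+vu^T:u,v\in\mathcal N\}$. This section has a lift with $|\mathcal N|^2$ inequalities, and its width is at most $4q\sqrt{\log|\mathcal N|}=O(n/\sqrt r)$.
\end{proof}

Let $R=1+\epsilon$ lie between a large constant and $\sqrt{n/\log n}$. Then the least number of blocks is $\exp(\Theta(n/R^2))$ as long as $k\log(2k)\le c'n/(2R^2)$. It falls to at most $n^2$ when $k$ reaches a constant multiple of $n/R^2$.

\subsection{Replacing a Block by Linear Inequalities}
The important feature of the next statement is that the exponent of the accuracy $\eta$ does not depend on $k$.

\begin{proposition}\label{prop:lin}
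There is an absolute constant $C$ with the following property. Let $f:H_n\to\bS_+^k$ satisfy $\tr f\le1$, and let $0<\eta\le1/2$. There are finitely many weights $\lambda_a\ge0$, functions $c_a:H_n\to[0,1]$ and vectors $v_a$ in the unit ball of $\RR^k$ such that
\[
 \Big\|T_{1/3}f-\sum_a\lambda_ac_av_av_a^T\Big\|_2\le\eta
 \qquad\text{and}\qquad
 \sum_a\lambda_a\le\Lambda:=\big((2k)^k/\eta\big)^C .
\]
\end{proposition}

We prove this by duality. From a separating function $h$, we construct a vector $v$ for which $v^Th(x)v$ is often positive. The vector is built from two points of a random subcube through $x$. These points are chosen so that they are nevertheless independent of $x$.

\paragraph{Step 1. Duality}
By the spectral theorem, $f$ is a sum of $k$ functions $\psi\psi^T$ with $\|\psi(x)\|\le1$. It suffices to treat each of them with accuracy $\eta/k$. So we may assume $f=\psi\psi^T$, at the cost of increasing $C$.

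The admissible sums form a compact convex set. If the conclusion fails, then there is $h:H_n\to\bS^k$ with $\|h\|_2=1$ and
\[
 1\ge\E\ip{T_{1/3}f}{h}>\eta+\Lambda\sup_{\|v\|\le1}\E[v^Th(x)v]_+ .
\]
Let $x$ be uniform in $H_n$. Form a subcube $Q\ni x$ by fixing each coordinate independently with probability $1/3$. Given $Q$, the point $x$ is uniform in $Q$. Put $f_Q=\E_{y\in Q}f(y)$, so that $\E[f_Q\mid x]=T_{1/3}f(x)$.

Let $\xi=\eta/4$, and call $(Q,x)$ \emph{good} if $\ip{f_Q}{h(x)}\ge\xi(1+\|h(x)\|_F)$. By Cauchy--Schwarz, $\eta<2\xi+\Pr[\text{good}]^{1/2}$, and so $\Pr[\text{good}]\ge4\xi^2$. Now replace $h$ by $h/(1+\|h\|_F)$. Then $\|h(x)\|_F\le1$, good pairs satisfy $\ip{f_Q}{h(x)}\ge\xi$, and
\begin{equation}\label{eq:dual}
 \E[v^Th(x)v]_+<1/\Lambda\qquad\text{whenever }\|v\|\le1 .
\end{equation}

\paragraph{Step 2. Cells in a Subcube}
Put $K=(129k^2)^k$, $\delta=\xi^2/(3k)$, $\beta=\delta/(32kK)$ and $\lambda=\xi/(256k^4)$. For each $Q$ we construct at most $K$ subsets of $Q$, called \emph{cells}, each of relative measure at least $\beta$. They do not depend on $x$, and they have the following property.
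\begin{itemize}
\item[$(*)$] If $(Q,x)$ is good, then there are cells $B_1,B_2$ such that, for all $y_1\in B_1$ and $y_2\in B_2$, the $2\times2$ matrix $\big(\psi(y_a)^Th(x)\psi(y_b)\big)_{a,b}$ has an eigenvalue at least $\lambda$.
\end{itemize}

Let $M=f_Q+\delta I_k$ and $u(y)=M^{-1/2}\psi(y)$. Then $\|u\|^2\le1/\delta$, and the measure $\nu(y)=\|u(y)\|^2/|Q|$ on $Q$ has mass at most $k$. On its support, write $\bar u=u/\|u\|$.

Discard the points with $\|u\|^2<1/(32k)$. Using a net of the sphere, split the other points into at most $K$ classes on each of which $\bar u$ has diameter at most $1/(32k^2)$. Then discard the classes of $\nu$-mass below $1/(32kK)$. The remaining classes are the cells. Each has relative measure at least $\beta$, and the discarded points have $\nu$-mass at most $1/(16k)$.

To verify $(*)$, write $h=h(x)$, $\tilde h=M^{1/2}hM^{1/2}$, $s=\|\tilde h\|_F$ and $s_0=\|f_Q^{1/2}hf_Q^{1/2}\|_F$. Then $s_0^2\ge\ip{f_Q}h^2/k\ge\xi^2/k$, and
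\[
 s_0^2\le s^2=s_0^2+2\delta\tr(hf_Qh)+\delta^2\|h\|_F^2\le s_0^2+3\delta\le2s_0^2 .
\]
Let $\Gamma(y_1,y_2)=\big(\bar u(y_a)^T\tilde h\bar u(y_b)\big)_{a,b}$. Its entries are bounded by $s$ in absolute value, and
\[
 \lambda_{\max}(\Gamma)\ge\frac{\Gamma_{11}+\Gamma_{22}}2+|\Gamma_{12}|,\qquad
 \int\Gamma_{aa}\,d\nu(y_a)=\ip{f_Q}h>0,\qquad
 \iint\Gamma_{12}^2\,d\nu\,d\nu=s_0^2 .
\]
Hence $\iint\lambda_{\max}(\Gamma)\,d\nu\,d\nu\ge s_0^2/s\ge s/2$. The pairs that contain a discarded point have mass at most $1/8$, and contribute at most $s/4$. So some pair of points, lying in cells $B_1$ and $B_2$, has $\lambda_{\max}(\Gamma)\ge s/(4k^2)$.

Moving these points within their cells changes each entry of $\Gamma$ by at most $s/(16k^2)$. Thus $\lambda_{\max}(\Gamma)\ge s/(8k^2)$ throughout $B_1\times B_2$. The matrix in $(*)$ is $\Gamma$ multiplied on both sides by $\operatorname{diag}(\|u(y_1)\|,\|u(y_2)\|)$. Its largest eigenvalue is therefore at least $s/(256k^3)\ge\lambda$.

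\paragraph{Step 3. Two Points That Are Independent of $x$}
Given $(Q,x)$, obtain $Y_1,Y_2\in Q$ independently from $x$ by flipping each free coordinate with probability $3/4$. Averaged over $Q$, the pair $(x_iY_{1,i},\,x_iY_{2,i})$ takes the values $(1,1)$ and $(-1,-1)$ with probabilities
\[
 \frac13+\frac23\cdot\frac1{16}=\frac38\qquad\text{and}\qquad\frac23\cdot\frac9{16}=\frac38 .
\]
It takes each of the other two values with probability $1/8$. This law is invariant under negation, and the coordinates are independent. Hence $(Y_1,Y_2)$ is independent of $x$.

For each cell $B$, Lemma~\ref{lem:rev} in the cube $Q$ gives $\E_{x\in Q}\big[1/\Pr(Y_1\in B\mid Q,x)\big]\le\beta^{-2}$. Put $\omega=\xi^2\beta^2/K$. By Markov's inequality and a union bound, all cells satisfy $\Pr(Y_1\in B\mid Q,x)\ge\omega$, except with probability $\xi^2$. By $(*)$, the matrix $\big(\psi(Y_a)^Th(x)\psi(Y_b)\big)_{a,b}$ therefore has an eigenvalue at least $\lambda$ with probability at least $\xi^2\omega^2$.

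This matrix has norm at most $2$. So, on that event, its quadratic form is at least $\lambda/2$ on an arc of the unit circle of length $\lambda/4$. Take an independent uniform angle $\varphi$, and set
\[
 v=\big(\psi(Y_1)\cos\varphi+\psi(Y_2)\sin\varphi\big)/\sqrt2 .
\]
Then $\|v\|\le1$, $v$ is independent of $x$, and $\E[v^Th(x)v]_+\ge\xi^2\omega^2\lambda^2/(32\pi)$. For a large absolute constant $C$, this is at least $1/\Lambda$. That contradicts \eqref{eq:dual}. \qed

\subsection{Proof of Theorem \ref{thm:random}}
We need one more tool, which handles the scalar functions produced by Proposition~\ref{prop:lin}. It is important below that $\mu_f$ does not depend on $g$.

\begin{lemma}\label{lem:conv}
To each $f:H_n\to\RR_+$ one can assign a measure $\mu_f$ on the subsets of $[n]$, of total mass $\|f\|_2^2$, so that the following holds. For all $f,g\ge0$ we have $T_{1/9}(f*g)=\sum_Ip_I$, where $p_I\ge0$ depends only on $z_I$ and
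\[
 \E p_I\le4^{-|I|}\sqrt{\mu_f(I)\mu_g(I)} .
\]
\end{lemma}

\begin{proof}
We use induction on $n$. For $n=0$, take $\mu_f(\emptyset)=f^2$. For $n\ge1$, write $f=\bar f+x_nf'$, so that $|f'|\le\bar f$. For $\sigma=\pm1$, the functions $f^\sigma=\bar f+\sigma|f'|/3$ and $f_\sigma=[\sigma f']_+$ are nonnegative on $H_{n-1}$. Use the same notation for $g$, and put $P(f,g)=T_{1/9}(f*g)$. Then
\begin{align*}
 P(f,g)&=P(\bar f,\bar g)+\frac{z_n}9P(f',g')\\
 &=\frac12\sum_\sigma P(f^\sigma,g^{-\sigma})+\frac19\sum_{\sigma,\sigma'}(1+\sigma\sigma'z_n)P(f_\sigma,g_{\sigma'}),
\end{align*}
because the terms $\mp\frac19P(|f'|,|g'|)$ in the two sums cancel. Decompose each term by induction. For $I\subseteq[n-1]$, the first sum defines $p_I$ and the second defines $p_{I\cup\{n\}}$. Set
\[
 \mu_f(I)=\frac12\sum_\sigma\mu_{f^\sigma}(I),\qquad
 \mu_f(I\cup\{n\})=\frac89\sum_\sigma\mu_{f_\sigma}(I).
\]
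The total mass is $\|\bar f\|_2^2+\frac19\|f'\|_2^2+\frac89\|f'\|_2^2=\|f\|_2^2$. Both bounds on expectations follow from Cauchy--Schwarz. The second gains the factor $\frac19\cdot2\cdot\frac98=\frac14$.
\end{proof}

\paragraph{Step 1. Factorization}
Condition on the numbers $|G_{ij}|$. We may assume that $\sum_{i,j}|G_{ij}|=1$. Then $G_{ij}=|G_{ij}|A_{ij}$, where $A$ is a uniformly random symmetric sign matrix with zero diagonal. For a large absolute constant $C'$, put
\[
 d=\lceil C'L\rceil,\quad\tau=\frac1{8\sqrt d},\quad\rho=\frac1{27},\quad
 \theta=\frac{\rho^2\tau}4,\quad\eta=\frac{e^{-L}\theta}{8(N+1)k}.
\]
Call $A$ \emph{certified} if $h_S(G)\le\theta$. We will show that this has probability at most $e^{-L}$.

Let $F_A(x)=(\theta-x^TGx)/2$. For certified $A$, these functions take values in $[0,1]$. By Lemma~\ref{lem:fact} they have an $(N+1,k)$-factorization with $\tr f_i\le1$ and $\tr g_i\le k$. Apply Proposition~\ref{prop:lin} to every $f_i$ and pool the triples $(\lambda_a,c_a,v_a)$. Let $i(a)$ be the block that produced $a$. The total weight is at most $\Lambda'=(N+1)\Lambda$. For $C'$ large enough, we have $d\ge2$ and
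\begin{equation}\label{eq:d}
 e^{-d/2}\le\tfrac12e^{-L},\qquad 4k\Lambda'e^{-d/4}/\theta\le\tfrac14e^{-L},
\end{equation}
because $\log(k\Lambda'/\theta)=O(L+\log d)$ and $L\ge\log2$. The measure $\mu=\sum_a\lambda_a\mu_{c_a}$ has mass at most $\Lambda'$, and it does not depend on $A$.

\paragraph{Step 2. Local Distributions}
Call $I\subseteq[n]$ \emph{feasible} if $|I|\le d$ and $\|A_I\|_{op}\le1/\tau$. For a unit vector $v$, Hoeffding's inequality gives $\Pr[|v^TAv|>4\sqrt d]\le2e^{-4d}$. By a $\frac14$-net argument, a fixed set of size at most $d$ is infeasible with probability at most $2\cdot9^de^{-4d}\le e^{-d}$. Call $A$ \emph{typical} if the infeasible sets of size at most $d$ have $\mu$-mass at most $\Lambda'e^{-d/2}$. By Markov's inequality, $A$ is typical except with probability $e^{-d/2}$.

For feasible $I$, let $z_I$ be the sign vector of a centered Gaussian vector with covariance $\mathrm{Id}+\tau A_I$. Subsets of feasible sets are feasible, and these distributions are consistent. Define $\pE z^I$ by them for feasible $I$, set $\pE z^I=0$ otherwise, and extend linearly. Then $|\pE p|\le\|p\|_A$ for all $p$, and $\pE p\ge0$ whenever $p\ge0$ depends only on a feasible set. All pairs are feasible, and $\pE z_iz_j=\frac2\pi A_{ij}\arcsin\tau$ for $i\ne j$. Therefore
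\begin{equation}\label{eq:neg}
 \pE\,T_\rho F_A=\tfrac12\big(\theta-\tfrac2\pi\rho^2\arcsin\tau\big)\le-\theta/2 .
\end{equation}

\paragraph{Step 3. Concluding the Proof}
Fix a typical $A$. Let $Y$ be the set of $y\in H_n$ for which $A^y=(y_iy_jA_{ij})$ is certified, and let $\alpha$ be its measure. Note that $F_{A^y}(x)=F_A(xy)$. Let $g_i(y)$ be the factors of this function for $y\in Y$, and put $g_i(y)=0$ otherwise. Substituting $x=zy$ and averaging over $y$ gives
\[
 \alpha F_A(z)=\sum_i\E_y\ip{f_i(zy)}{g_i(y)} .
\]
Apply $T_\rho=T_{1/9}T_{1/3}$, and put $b_a(y)=v_a^Tg_{i(a)}(y)v_a\in[0,k]$. By Proposition~\ref{prop:lin} and Lemma~\ref{lem:conv},
\[
 \alpha T_\rho F_A=\sum_a\lambda_aT_{1/9}(c_a*b_a)+\zeta=\sum_Ip_I+\zeta,\qquad\|\zeta\|_A\le(N+1)k\eta ,
\]
where $p_I\ge0$ depends only on $z_I$. In particular, $\|p_I\|_A\le2^{|I|}\E p_I$. By Cauchy--Schwarz, every family $\mathcal I$ of sets satisfies
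\[
 \sum_{I\in\mathcal I}2^{|I|}\|p_I\|_A\le\sum_a\sum_{I\in\mathcal I}\lambda_a\sqrt{\mu_{c_a}(I)\mu_{b_a}(I)}\le k\sqrt{\Lambda'\mu(\mathcal I)} .
\]
Apply this to the infeasible sets of size at most $d$, and separately to the sets of size above $d$. The sum of $\|p_I\|_A$ over all infeasible $I$ is then at most $k\Lambda'(e^{-d/4}+2^{-d})$. Feasible sets contribute nonnegatively to $\pE$, so \eqref{eq:neg} gives
\[
 \alpha\theta/2\le(N+1)k\eta+2k\Lambda'e^{-d/4}.
\]
By \eqref{eq:d}, $\alpha\le e^{-L}/2$. If $A$ and $y$ are independent and uniform, then $A^y$ is uniform. Hence a uniform sign matrix is certified with probability at most $e^{-d/2}+e^{-L}/2\le e^{-L}$. Since $\theta\ge c/\sqrt L$ for an absolute constant $c>0$, the theorem follows. \qed

\begin{thebibliography}{GLMWZ16}
\bibitem[AM19]{AM} A. A. Ahmadi and A. Majumdar. DSOS and SDSOS optimization: more tractable alternatives to sum of squares and semidefinite optimization. \emph{SIAM J. Appl. Algebra Geom.} 3, 2019.
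\bibitem[Ave19]{Ave} G. Averkov. Optimal size of linear matrix inequalities in semidefinite approaches to polynomial optimization. \emph{SIAM J. Appl. Algebra Geom.} 3, 2019.
\bibitem[BDP15]{BDP} J. Bri\"et, D. Dadush and S. Pokutta. On the existence of 0/1 polytopes with high semidefinite extension complexity. \emph{Math. Program.} 153, 2015.
\bibitem[Bor82]{Bor} C. Borell. Positivity improving operators and hypercontractivity. \emph{Math. Z.} 180, 1982.
\bibitem[CLRS16]{CLRS} S. O. Chan, J. R. Lee, P. Raghavendra and D. Steurer. Approximate constraint satisfaction requires large LP relaxations. \emph{J. ACM} 63, 2016.
\bibitem[CMM09]{CMM} M. Charikar, K. Makarychev and Y. Makarychev. Integrality gaps for Sherali--Adams relaxations. \emph{STOC}, 2009.
\bibitem[Faw18]{Faw} H. Fawzi. On polyhedral approximations of the positive semidefinite cone. arXiv:1811.09649.
\bibitem[GLMWZ16]{GLMWZ} M. G\"o\"os, S. Lovett, R. Meka, T. Watson and D. Zuckerman. Rectangles are nonnegative juntas. \emph{SIAM J. Comput.} 45, 2016.
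\bibitem[GLV09]{GLV} N. Gvozdenovi\'c, M. Laurent and F. Vallentin. Block-diagonal semidefinite programming hierarchies for 0/1 programming. \emph{Oper. Res. Lett.} 37, 2009.
\bibitem[GPT13]{GPT} J. Gouveia, P. A. Parrilo and R. R. Thomas. Lifts of convex sets and cone factorizations. \emph{Math. Oper. Res.} 38, 2013.
\bibitem[GW95]{GW} M. X. Goemans and D. P. Williamson. Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming. \emph{J. ACM} 42, 1995.
\bibitem[H{\aa}s86]{Has} J. H{\aa}stad. Almost optimal lower bounds for small depth circuits. \emph{STOC}, 1986.
\bibitem[HST20]{HST} S. B. Hopkins, T. Schramm and L. Trevisan. Subexponential LPs approximate Max-Cut. \emph{FOCS}, 2020.
\bibitem[KL26]{KL} P. K. Kothari and A. D. Lin. Exponential lower bounds on semidefinite programming relaxations for CSPs. arXiv:2612.02300.
\bibitem[KMR17]{KMR} P. K. Kothari, R. Meka and P. Raghavendra. Approximating rectangles by juntas and weakly-exponential lower bounds for LP relaxations of CSPs. \emph{STOC}, 2017.
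\bibitem[LRS15]{LRS} J. R. Lee, P. Raghavendra and D. Steurer. Lower bounds on the size of semidefinite programming relaxations. \emph{STOC}, 2015.
\bibitem[MORSS06]{MORSS} E. Mossel, R. O'Donnell, O. Regev, J. E. Steif and B. Sudakov. Non-interactive correlation distillation, inhomogeneous Markov chains, and the reverse Bonami--Beckner inequality. \emph{Israel J. Math.} 154, 2006.
\bibitem[SP21]{SP} D. Song and P. A. Parrilo. On approximations of the PSD cone by a polynomial number of smaller-sized PSD cones. arXiv:2105.02080.
\end{thebibliography}

\appendix
\section{Proofs of Lemmas from Section \ref{sec:back}}

\subsection{Proof of Lemma \ref{lem:fact}}
(a) In \eqref{eq:lift}, replace the cone by its smallest face that contains the feasible set. This face is a product of PSD cones of sizes at most $k$, and $\mathcal A$ meets its relative interior. By conic duality, every affine $\ell$ that is nonnegative on $S$ satisfies $\ell(\pi(Z))=g_0+\sum_i\ip{Z_i}{g_i}$ for all feasible $Z$, where $g_0\ge0$ and $g_i\succeq0$. Let $(f_i(x))_i$ be a feasible preimage of $v_x$. Use one more block for $g_0$, and pad with zeros.

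(b) Fix $i$. Compress $f_i$ and $g_i$ to the span of the ranges of the matrices $f_i(x)$. Let $M\succ0$ maximize the determinant over their convex hull. First-order optimality gives $\tr(M^{-1}f_i(x))\le k$. Also, $\ip M{g_i}\le1$, because $\ip{f_i(x)}{g_i}\le1$ for all $x$. Replace $f_i$ by $M^{-1/2}f_iM^{-1/2}/k$ and $g_i$ by $kM^{1/2}g_iM^{1/2}$, and pad with zeros. \qed

\subsection{Proof of Lemma \ref{lem:KL}}
Let $\sigma=(1-\delta)^{1/L}$, so that $1-\sigma^2\ge\delta/L$. Starting from $B_0=B$, define
\[
 R_l=T_\sigma(B_l^{1/2}),\qquad B_{l+1}=T_\sigma B_l-R_l^2 .
\]
Thus $B_{l+1}(x)$ is the variance of $B_l^{1/2}(x\omega)$. Hence $0\preceq B_{l+1}\preceq T_\sigma\big((B_l^{1/2}-aI_k)^2\big)$ for every real $a$. If $B_l\preceq\beta_lI_k$, then $a=\sqrt{\beta_l}/2$ gives $B_{l+1}\preceq\beta_lI_k/4$. Also, $\E B_{l+1}\preceq\E B_l\preceq I_k$. By telescoping,
\[
 T_{1-\delta}B=\sum_{l<L}T_{\sigma^{L-1-l}}(R_l^2)+B_L .
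\]
Let $E=B_L$. Let $\Psi(x)$ be the horizontal concatenation of the matrices $\sqrt{p_l(\omega)}\,R_l(x\omega)$ over $l<L$ and $\omega\in H_n$, where $p_l$ is the law of the noise with parameter $\sigma^{L-1-l}$. Then $T_{1-\delta}B=\Psi\Psi^T+E$, and
\[
 \sum_U\sigma^{-2|U|}\|\hat\Psi(U)\|_F^2=\sum_{l<L}\sum_U\sigma^{-2|U|}\|\hat R_l(U)\|_F^2=\sum_{l<L}\E\tr B_l\le kL .
\]
Finally, $\binom us\sigma^{2u}\le(1-\sigma^2)^{-s}\le(L/\delta)^s$ by the binomial theorem. \qed

\subsection{Proof of Lemma \ref{lem:absorb}}
(a) It suffices to treat $1\pm z^U$ with $|U|\le d+2t$. Partition $U$ into $J,U_1,U_2$ with $|J|\le d$ and $|U_1|,|U_2|\le t$. Then $1\pm z^U=\frac12\sum_a\one_{\{z_J=a\}}(z^{U_1}\pm a^Jz^{U_2})^2$.

(b) It suffices to treat $q=p^2$, where $p$ is multilinear of degree at most $t$. Put $\rho=1-\delta$ and $p_I(z)=(\partial_Ip)(\rho z)$. Taylor expansion at $\rho z$ gives
\[
 T_\rho(p^2)=\sum_{|I|\le t}(1-\rho^2)^{|I|}p_I^2
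 \qquad\text{and}\qquad
 \hat p(U)=\sum_{I\supseteq U,\ |I|\le t}(-\rho z)^{I\setminus U}p_I(z).
\]
The second sum has at most $(2m)^t$ terms, each of degree at most $t$. The identity $M\sum_{i\le M}b_i^2-(\sum_{i\le M}b_i)^2=\sum_{i<i'}(b_i-b_{i'})^2$ therefore shows that
\[
 (2m)^t\sum_{I\supseteq U}p_I^2-\hat p(U)^2\in\Sigma_{0,t}.
\]
Summing over $U$ gives $(4m)^t\sum_Ip_I^2-\E p^2\in\Sigma_{0,t}$. The claim follows, since $(1-\rho^2)^{|I|}\ge\delta^t$ for $|I|\le t$. \qed

\end{document}
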